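\documentclass{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}_2}
\def\h{\mathfrak{h}}
\def\al{\alpha}
\def\be{\beta}
\def\de{\delta}
\def\De{\Delta}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\Th{\Theta}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Sharp Reverse Minkowski Inequality for Cosets]
{A Sharp Reverse Minkowski Inequality for Cosets of Integral Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
By Minkowski's theorem, a lattice of small covolume has many short vectors.
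Dadush conjectured, and Regev and Stephens-Davidowitz proved \cite{RS1}, that
a lattice without dense sublattices has few of them (see \cite{LRR} for a recent
approach). Such \emph{reverse Minkowski inequalities} are usually stated for the
\emph{Gaussian mass}
\[
\Th_C(q)=\sum_{v\in C}q^{|v|^2},\qquad 0<q<1,
\]
of a lattice or a lattice coset $C$. Their sharp form is a basic open problem.

Let $Q$ be an integral lattice of rank $n$. The question whether
$\Th_Q\le\Th_{\Z^n}$ was raised in \cite{RS2}. The answer is positive for
unimodular lattices of rank at most $32$ \cite{K1}, for lattices built from binary
self-dual codes \cite{K2}, and for extremal unimodular lattices \cite{SDS}.
The number $1/\Th_Q(q)$ is the largest atom of the discrete Gaussian distribution
on $Q$. The inhomogeneous version of the problem asks how small the largest atom
can be on an arbitrary coset of $Q$. In other words, it asks how many
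points of $Q$ can be almost closest to a given point of space.

In this paper we solve the inhomogeneous problem in every rank and at every scale.
Our main result, Theorem \ref{tmain}, states that a coset $C$ of minimal
norm $\mu(C)$ satisfies
\begin{equation}\label{intro}
\sum_{v\in C}q^{|v|^2-\mu(C)}\le\Bigl(\sum_{k\in\Z}q^{k(k+1)}\Bigr)^n,
\end{equation}
with equality only for $\Z^n+(\frac12,\dots,\frac12)$.
The same method determines the exponential growth rate of the largest subset of $\R^n$
with squared distances in $\{1,\dots,s\}$, for $s$ proportional to $n$
(Theorem \ref{tdist}). This is a Euclidean analogue, at the exponential scale, of
Kleitman's diameter theorem \cite{Kl}, and for these sets it improves the bound
$\binom{n+s}{s}$ of \cite{BBS, Bl}. We also bound the characters of
twisted modules over lattice vertex algebras (Theorem \ref{ttw}).

We do not settle the homogeneous question of \cite{RS2}, nor do we treat
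non-integral lattices. For $C=Q$ we obtain $\Th_Q(q)\le q^{-n/16}\Th_{\Z^n}(q)$.

The proof compares the degree of a determinant over $\F[z]$ with its orders of
vanishing at two points. The matrices $\bigl((1+z)^{x\cdot y}\bigr)$ over
$\mathbb F_p[z]$ were used by Arsovski \cite{A}, and then by Dhar \cite{D}, in the Kakeya
problem. We enlarge them by rows and columns labelled by partitions. In
characteristic two the enlarged matrix factors through an exterior algebra, and this
makes the count of zeros exact.

\section{Preliminaries}
This section fixes the notation and records a consequence of the Cauchy identity.
Throughout, $q$ and $t$ are real numbers in $(0,1)$, and $r_+=\max(r,0)$.

\subsection{Lattices and Cosets}
All lattices are positive definite. We denote the bilinear form by $(\cdot|\cdot)$ and
call $|v|^2=(v|v)$ the \emph{norm} of $v$. A lattice $Q$ is \emph{integral} if it is
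contained in its dual $Q^*$. A \emph{coset} of $Q$ is a set $C=Q+x$ with $x\in\R\otimes Q$.
We put
\begin{equation}
\mu(C)=\min_{v\in C}|v|^2,\qquad \bar\Th_C(q)=q^{-\mu(C)}\Th_C(q).
\end{equation}

\subsection{Triangular Numbers}
The integers $2k^2-k$ $(k\in\Z)$ list the triangular numbers $0,1,3,6,\dots$ once each.
By the Jacobi triple product identity, their generating function is
\begin{equation}\label{psi}
\psi(t)=\sum_{k\in\Z}t^{2k^2-k}
=\prod_{m\ge1}(1-t^{4m})(1+t^{2m-1})
=\prod_{m\ge1}(1-t^m)(1+t^m)^2 .
\end{equation}
Note that
\begin{equation}\label{rankone}
\bar\Th_{\Z+1/4}(q)=\psi(q^{1/2}),\qquad \bar\Th_{\Z+1/2}(q)=2\psi(q^2).
\end{equation}

The \emph{weight} of a finite set $\al\subset\Z_{\ge0}$ is
$w(\al)=\sum_{i\in\al}(2i+1)$. The size of a partition $\la$ is denoted by $|\la|$.
We extend both notions to $n$-tuples by addition. Summing over all $n$-tuples, we have
\begin{equation}\label{gen}
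\sum_{\al}t^{w(\al)}=\prod_{m\ge1}(1+t^{2m-1})^n,\qquad
\sum_{\la}t^{4|\la|}=\prod_{m\ge1}(1-t^{4m})^{-n}.
\end{equation}

\subsection{Symmetric Functions}
Let $s=(s_1,\dots,s_k)$ be variables, and let $\la$ be a partition with at most $k$ parts.
We write $[s^\la]$ for the coefficient of $s_1^{\la_1}s_2^{\la_2}\cdots$.
The same notation applies to $n$ groups of variables and an $n$-tuple
$\la=(\la^1,\dots,\la^n)$.

For $1\le i\le n$, take a group $s^i$ of $k_i$ variables and a group $u^i$ of $l_i$
variables, and put
\begin{equation}\label{omega}
\Omega=\prod_{i=1}^n\prod_{a=1}^{k_i}\prod_{b=1}^{l_i}(1+s^i_a+u^i_b)^{-1}\in\F[[s,u]].
\end{equation}

\begin{lemma}\label{lcauchy}
Suppose that $k_i,l_i\ge d$ for all $i$. Then the matrix
$\bigl([s^\la u^\nu]\,\Omega\bigr)$, indexed by the $n$-tuples of partitions
with $|\la|,|\nu|\le d$, is invertible over $\F$.
\end{lemma}
\begin{proof}
Let $R(s)$ be the ring of power series over $\F$ that are symmetric in each group $s^i$,
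taken modulo terms of total degree greater than $d$. Define $R(u)$ likewise.
The functionals $[s^\la]$ with $|\la|\le d$ form the basis dual to the products of
monomial symmetric polynomials. So we must show that the image of $\Omega$ in
$R(s)\otimes R(u)$ is a nondegenerate tensor.

For single variables $s,u$, one has
\[
1+s+u=(1+s)(1+u)\Bigl(1-\frac{s}{1+s}\,\frac{u}{1+u}\Bigr).
\]
Hence $\Omega$ is obtained from $\Omega_0=\prod_{i,a,b}(1-s^i_au^i_b)^{-1}$ by
replacing every variable $x$ with $x/(1+x)$, and then multiplying by a unit of $R(s)$
and a unit of $R(u)$. These operations are linear automorphisms of the two tensor factors.
By the Cauchy identity \cite[I.4]{M}, $\Omega_0=\sum_\la S_\la(s)S_\la(u)$,
where $S_\la$ is the product of the Schur polynomials of $\la^1,\dots,\la^n$.
Schur polynomials form an integral basis of the symmetric polynomials \cite[I.3]{M},
so the $S_\la$ with $|\la|\le d$ form bases of $R(s)$ and $R(u)$.
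Thus $\Omega_0$ is nondegenerate, and so is $\Omega$.
\end{proof}

\section{A Determinant in Characteristic Two}\label{sdet}
In this section we prove an inequality for the standard pairing on $\Z^n$
(Theorem \ref{tcore}). All the results about lattices will be deduced from it.

\subsection{The Kernel}
Let $s=(s_1,\dots,s_k)$ and $u=(u_1,\dots,u_l)$.

\begin{definition}
The \emph{kernel} is the power series
\begin{equation}\label{ker}
K_{k,l}=\prod_{a=1}^k\prod_{b=1}^l\Bigl(1+\frac{z}{1+z(s_a+u_b)}\Bigr)\in\F[z][[s,u]].
\end{equation}
For partitions $\la,\nu$ with at most $k$ and $l$ parts, respectively, we set
$K_{k,l}^{\la,\nu}(z)=[s^\la u^\nu]\,K_{k,l}\in\F[z]$.
\end{definition}

We denote by $\ord_0$ and $\ord_1$ the orders of vanishing at $z=0$ and $z=1$.

\begin{lemma}\label{ldeg}
Let $d=|\la|+|\nu|$.

\textup{(i)} The polynomial $K_{k,l}^{\la,\nu}$ has degree at most $kl+d$, and its
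coefficient of $z^{kl+d}$ is $[s^\la u^\nu]\prod_{a,b}(1+s_a+u_b)^{-1}$.

\textup{(ii)} $\ord_1K_{k,l}^{\la,\nu}\ge kl-d$.
\end{lemma}
\begin{proof}
Rescaling $s$ and $u$ by $z$, we find
\[
K_{k,l}^{\la,\nu}=z^d\,[s^\la u^\nu]\prod_{a,b}\frac{(1+z)+s_a+u_b}{1+s_a+u_b}.
\]
The product of the numerators is monic of degree $kl$ in $z$, which gives (i).
Its homogeneous part of degree $j$ in $s,u$ is divisible by $(1+z)^{kl-j}$,
and only the parts with $j\le d$ contribute. This gives (ii).
\end{proof}

\begin{remark}
In a module over a lattice vertex algebra twisted by $-1$, the product of the
vertex operators of $a$ and $b$ at the points $\zeta^2$ and $\omega^2$ contains the factor
$\bigl((\zeta-\omega)/(\zeta+\omega)\bigr)^{(a|b)}$; see \cite{FLM} and
\cite[Section 4.2]{BK}. The kernel \eqref{ker} is a product of analogous factors, with the
involution $\zeta\mapsto-\zeta$ replaced by $\zeta\mapsto\zeta+1$.
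The partitions play the role of the Heisenberg oscillators.
\end{remark}

\subsection{The Fermionic Expansion}
To study the kernel at $z=0$, we expand it in Cauchy determinants, in the spirit of
Wick's formula for free fermions. Let $f(x)=1+1/x$. For $I\subset\{1,\dots,k\}$, put
\[
A_I(s)=\prod_{\substack{1\le a<a'\le k\\ \{a,a'\}\cap I\ne\emptyset}}f(s_a+s_{a'}).
\]

\begin{lemma}\label{lwick}
In the field $\F(s_1,\dots,s_k,v_1,\dots,v_l)$, we have
\begin{equation}\label{wick}
\prod_{a=1}^k\prod_{b=1}^lf(s_a+v_b)
=\sum_{|I|=|J|}A_I(s)\,A_J(v)\,\det\Bigl(\frac1{s_a+v_b}\Bigr)_{a\in I,\,b\in J},
\end{equation}
where $I\subset\{1,\dots,k\}$, $J\subset\{1,\dots,l\}$, and the empty determinant is $1$.
\end{lemma}
\begin{proof}
We use induction on $k$, for all $l$ at once. For $k=0$ both sides equal $1$.
Let $k\ge1$. Denote the two sides by $L(s;v)$ and $R(s;v)$, and regard them as
rational functions of $s_1$. Write $s'$ for the list $s$ without $s_1$.
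The only possible poles are at $s_1=s_a$ $(a>1)$ and $s_1=v_b$, and they are at most simple.

First, $R$ has no pole at $s_1=s_a$. Indeed, the factor $f(s_1+s_a)$ occurs only when
$I$ meets $\{1,a\}$. If $I$ contains both elements, the determinant vanishes at $s_1=s_a$
and cancels the pole. The remaining terms come in pairs $I=I'\cup\{1\}$, $I=I'\cup\{a\}$,
with the same $J$. Such a pair has the form
\[
f(s_1+s_a)\bigl(H(s_1,s_a)+H(s_a,s_1)\bigr),
\]
where $H$ is regular at $s_1=s_a$. Its residue is $2H(s_a,s_a)=0$.

Next, fix $b$, and write $v'$ for the list $v$ without $v_b$. Put
\[
P=\prod_{a>1}f(s_a+v_b)\prod_{b'\ne b}f(v_b+v_{b'}).
\]
The residue of $L$ at $s_1=v_b$ is $P\,L(s';v')$. The residue of $R$ comes from
the terms with $I=I'\cup\{1\}$ and $J=J'\cup\{b\}$. For these,
\[
A_I(s)=A_{I'}(s')\prod_{a>1}f(s_1+s_a),\qquad
A_J(v)=A_{J'}(v')\prod_{b'\ne b}f(v_b+v_{b'}),
\]
and the residue of the determinant is its $(I',J')$ minor. So the residue of $R$
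is $P\,R(s';v')$. By induction, $L-R$ has no finite poles.

Finally, let $s_1\to\infty$. All factors $f$ that involve $s_1$ tend to $1$, and the
determinants with $1\in I$ tend to $0$. Therefore $L-R$ tends to
$L(s';v)-R(s';v)=0$. Hence $L=R$.
\end{proof}

\begin{proposition}\label{pfac}
There are elements $c_{\al,\be}$ and $\phi_\al(k,\la)$ of\/ $\F$ such that,
for all $k,l,\la,\nu$,
\begin{equation}\label{fac}
K_{k,l}^{\la,\nu}(z)=\sum_{\al,\be}\phi_\al(k,\la)\;
c_{\al,\be}\,z^{(w(\al)+w(\be))/2}\;\phi_\be(l,\nu)
\end{equation}
in $\F[[z]]$. The sum is over pairs of finite subsets of\/ $\Z_{\ge0}$ of the same cardinality.
\end{proposition}
\begin{proof}
Put $v_b=u_b+z^{-1}$ in \eqref{wick}. The left-hand side becomes $K_{k,l}$.
Since the characteristic is two, $A_J(v)=A_J(u)$ does not depend on $z$. Moreover,
\[
\frac1{s_a+v_b}=\sum_{i,j\ge0}\binom{i+j}{i}z^{i+j+1}s_a^iu_b^j .
\]
The Cauchy--Binet formula, applied modulo each power of $z$, now gives
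\begin{equation}\label{fac2}
K_{k,l}=\sum_{\al,\be}\Phi_\al(s)\,c_{\al,\be}\,z^{(w(\al)+w(\be))/2}\,\Phi_\be(u),
\end{equation}
where
\[
c_{\al,\be}=\det\Bigl(\binom{i+j}{i}\Bigr)_{i\in\al,\,j\in\be},\qquad
\Phi_\al(s)=\sum_{|I|=|\al|}A_I(s)\det\bigl(s_a^i\bigr)_{a\in I,\,i\in\al}.
\]
Each power of $z$ occurs in finitely many terms of \eqref{fac2}. Its coefficient on
the left lies in $\F[s]\otimes\F[u]$, and on the right in
$\F(s)\otimes\F(u)\subset\F(s,u)$.

For each pair $(k,\la)$, fix any $\F$-linear extension of $[s^\la]$ from
$\F[s_1,\dots,s_k]$ to $\F(s_1,\dots,s_k)$, and let $\phi_\al(k,\la)$ be its value
on $\Phi_\al$. Applying the tensor product of two such functionals to the coefficients
of \eqref{fac2}, we obtain \eqref{fac}.
\end{proof}

\subsection{Counting the Zeros}\label{scount}
Let $A$ be a set with maps $x,y\colon A\to\Z^n$ and $\xi,\eta,E\colon A\to\R$. Put
\[
D(a,b)=\xi(a)+\eta(b)-x(a)\cdot y(b).
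\]
In the rest of this section we assume that, for all $a,b\in A$,
\begin{equation}\label{hyp}
D(a,a)=0,\qquad D(a,b)>0\ \text{ if } a\ne b,\qquad 2D(a,b)\le E(a)+E(b).
\end{equation}
In particular, $E\ge0$. From now on $\la,\nu$ denote $n$-tuples of partitions,
and $\al,\be$ denote $n$-tuples of finite subsets of $\Z_{\ge0}$.

\begin{proposition}\label{pcount}
For every $r\ge0$,
\begin{equation}\label{count}
\sum_{a\in A}\sum_\la\bigl(r-E(a)-4|\la|\bigr)_+\le\sum_\al\bigl(r-w(\al)\bigr)_+ .
\end{equation}
\end{proposition}
\begin{proof}
It suffices to treat a finite set $A$. Let $(a_p,\la_p)$, $1\le p\le N$, be all the
pairs with $E(a)+4|\la|<r$. Add a large integer to all coordinates of the
vectors $x(a)$ and $y(a)$, so that the resulting vectors $k(a)$ and $l(a)$ have
all coordinates at least $r$. Consider the matrix
\[
G_{p,p'}=\prod_{i=1}^nK_{k_i(a_p),\,l_i(a_{p'})}^{\la_p^i,\,\la_{p'}^i}(z),
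\qquad 1\le p,p'\le N,
\]
and its determinant $\De\in\F[z]$. Put
\[
T=\sum_pk(a_p)\cdot l(a_p),\qquad \La=\sum_p|\la_p|,\qquad S=\sum_pE(a_p).
\]
The quantity $k(a)\cdot l(b)+D(a,b)$ is a function of $a$ plus a function of $b$.
Hence, for any permutation $\pi$ of $\{1,\dots,N\}$,
\begin{equation}\label{perm}
\sum_pk(a_p)\cdot l(a_{\pi p})=T-\de(\pi),\qquad \de(\pi):=\sum_pD(a_p,a_{\pi p}).
\end{equation}
By \eqref{hyp}, we have $0\le\de(\pi)\le S$, and $\de(\pi)=0$ exactly when
$a_{\pi p}=a_p$ for all $p$.

1. \emph{The degree.} By Lemma \ref{ldeg}(i) and \eqref{perm}, the term of $\De$
corresponding to $\pi$ has degree at most $T+2\La-\de(\pi)$. So only the permutations
with $\de(\pi)=0$ contribute to the coefficient of $z^{T+2\La}$, and this coefficient is a
product of determinants, one for each $a$ that occurs among the $a_p$. The tuples
$\la$ paired with a given $a$ are all those of size at most some $d\le r$.
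By Lemma \ref{ldeg}(i), the corresponding determinant is that of
Lemma \ref{lcauchy}. Therefore
\begin{equation}\label{z1}
\De\ne0,\qquad\deg\De=T+2\La .
\end{equation}

2. \emph{The zero at $z=1$.} By Lemma \ref{ldeg}(ii) and \eqref{perm}, the term
corresponding to $\pi$ vanishes at $z=1$ to order at least $T-\de(\pi)-2\La$. Thus
\begin{equation}\label{z2}
\ord_1\De\ge T-S-2\La .
\end{equation}

3. \emph{The zero at $z=0$.} Let $w_1\le w_2\le\cdots$ be the weights of all
$n$-tuples $\al$, listed with multiplicity. Multiplying $n$ copies of \eqref{fac},
we get $G=UBV$, where $U$ and $V$ have entries in $\F$ and
\[
\ord_0B_{\al,\be}\ge\bigl(w(\al)+w(\be)\bigr)/2 .
\]
(Here $B_{\al,\be}=0$ unless $\al^i$ and $\be^i$ have the same cardinality for every $i$.)
Modulo any power of $z$, the matrix $B$ has finitely many nonzero entries.
An $N\times N$ minor of $B$ involves $N$ distinct tuples $\al$ and $N$ distinct tuples $\be$,
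so its order is at least $w_1+\dots+w_N$. By the Cauchy--Binet formula,
\begin{equation}\label{z3}
\ord_0\De\ge w_1+\dots+w_N .
\end{equation}

Since $\ord_0\De+\ord_1\De\le\deg\De$, Eqs.\ \eqref{z1}--\eqref{z3} give
$w_1+\dots+w_N\le S+4\La$. Hence the left-hand side of \eqref{count} equals
\[
Nr-S-4\La\le\sum_{p=1}^N(r-w_p)\le\sum_\al\bigl(r-w(\al)\bigr)_+ . \qedhere
\]
\end{proof}

\begin{theorem}\label{tcore}
Under the assumptions \eqref{hyp}, one has
\begin{equation}\label{core}
\sum_{a\in A}t^{E(a)}\le\psi(t)^n,\qquad 0<t<1.
\end{equation}
If equality holds for one value of $t$, then it holds for all $t$.
\end{theorem}
\begin{proof}
For $e\ge0$ we have $(\log t)^2\int_0^\infty(r-e)_+\,t^r\,dr=t^e$.
Integrating \eqref{count} in this way and using \eqref{gen}, we get
\[
\sum_{a\in A}t^{E(a)}\prod_{m\ge1}(1-t^{4m})^{-n}\le\prod_{m\ge1}(1+t^{2m-1})^n .
\]
By \eqref{psi}, this is \eqref{core}.

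The right-hand side of \eqref{count} is finite for every $r$. It follows that both sides
are locally finite sums, and hence are continuous in $r$. If their integrals agree for one $t$,
then they agree identically, and so their integrals agree for all $t$.
\end{proof}

\section{Inequalities for an Integral Lattice}
We now apply Theorem \ref{tcore} to an integral lattice $Q$ of rank $n$.
We treat in turn sets of bounded diameter, cosets, and twisted modules.

\subsection{Sets of Bounded Diameter}
The following inequality resembles, in its form, the infimal convolution inequalities
of Maurey \cite{Ma}.

\begin{proposition}\label{pfun}
Let $A$ be a subset of a coset of $Q$, and let $E\colon A\to\R$ satisfy
\[
E(a)+E(b)\ge|a-b|^2,\qquad a,b\in A .
\]
Then $\sum_{a\in A}t^{E(a)}\le\psi(t)^n$. Equality for one $t$ implies equality for all $t$.
\end{proposition}
\begin{proof}
After a translation, $A\subset Q$. Choose a basis $e_1,\dots,e_n$ of $Q$.
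Let $x(a)$ be the coordinate vector of $a$, and let $y_i(b)=(e_i|b)\in\Z$.
Then $x(a)\cdot y(b)=(a|b)$. With $\xi(a)=\eta(a)=|a|^2/2$ we have
$D(a,b)=|a-b|^2/2$, so Theorem \ref{tcore} applies.
\end{proof}

For a positive integer $s$, let $F(n,s)$ be the largest size of a subset of $\R^n$ in which
the squared distance between any two distinct points lies in $\{1,\dots,s\}$.
Let $b(n,s)$ be the number of $n$-tuples of triangular numbers with sum at most $s$.

\begin{theorem}\label{tdist}
For all $n,s\ge1$ and $0<t<1$,
\begin{equation}\label{dist}
\tfrac12\,b(n,s)\le F(n,s)\le t^{-s}\psi(t)^n .
\end{equation}
If $n\to\infty$ and $s/n\to\rho\in(0,\infty)$, then
\begin{equation}\label{rate}
F(n,s)^{1/n}\longrightarrow\min_{0<t<1}t^{-\rho}\psi(t).
\end{equation}
\end{theorem}
\begin{proof}
Take a set as in the definition of $F(n,s)$, translate it so that it contains $0$,
and multiply it by $\sqrt2$. In the resulting set $A$, all squared distances are even
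and at most $2s$. By polarization, all inner products are integers. The group generated
by $A$ has no nonzero vectors of norm less than $1$, so it is an integral lattice of
rank at most $n$. Proposition \ref{pfun} with $E=s$ gives the upper bound.

For integers $j,k$ we have
\[
(2j^2-j)+(2k^2-k)-(j-k)^2=(j+k)(j+k-1)\ge0 .
\]
Hence the $b(n,s)$ points $x\in\Z^n$ with $\sum_i(2x_i^2-x_i)\le s$ have squared
distances at most $2s$. At least half of them have the same parity of $\sum_ix_i$,
and the squared distances between these are even. Dividing by $\sqrt2$, we get the lower bound.

It remains to estimate $b(n,s)$ from below. Give each triangular number $e$ the
probability $t^e/\psi(t)$. The mean $\rho(t)$ of this distribution increases continuously
from $0$ to $\infty$, so $\rho(t_0)=\rho$ for some $t_0$. Fix $t<t_0$ and $\varepsilon>0$.
By the law of large numbers, the sum of $n$ independent samples lies in
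$[n(\rho(t)-\varepsilon),s]$ with probability $1-o(1)$. Each such $n$-tuple has probability
at most $t^{n(\rho(t)-\varepsilon)}\psi(t)^{-n}$. Therefore
$\liminf b(n,s)^{1/n}\ge t^{\varepsilon-\rho(t)}\psi(t)$.
Letting $\varepsilon\to0$ and $t\to t_0$, we obtain the lower bound $t_0^{-\rho}\psi(t_0)$.
Together with \eqref{dist}, this proves \eqref{rate}.
\end{proof}

\begin{remark}
For $s=n$ the limit \eqref{rate} is about $3.10$, while the bound $\binom{n+s}{s}$ gives $4$.
The link between triangular numbers and diameters of subsets of $\Z^n$, which we used
for the lower bound, appears in the work of Naslund \cite{N}.
\end{remark}

\subsection{The Gaussian Mass of a Coset}
We first prove a bound that is attained by $(\Z+\frac14)^n$.

\begin{proposition}\label{pquarter}
For every $y\in\R\otimes Q$,
\begin{equation}\label{quarter}
\Th_{Q+y/2}(q)\le q^{\mu(Q+y)/4}\,\psi(q^{1/2})^n .
\end{equation}
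Equality for one $q$ implies equality for all $q$.
\end{proposition}
\begin{proof}
If $a,b\in Q+y/2$, then $a+b\in Q+y$. Hence
\[
|a-b|^2=2|a|^2+2|b|^2-|a+b|^2\le E(a)+E(b),
\]
where $E(a)=2|a|^2-\mu(Q+y)/2$. Now apply Proposition \ref{pfun} with $t=q^{1/2}$.
\end{proof}

\begin{corollary}
$\Th_Q(q)\le\psi(q^{1/2})^n\le q^{-n/16}\,\Th_{\Z^n}(q)$.
\end{corollary}
\begin{proof}
The first inequality is the case $y=0$. The second follows from \eqref{rankone},
because $\Th_{\Z+1/4}\le\Th_\Z$ by Poisson summation.
\end{proof}

Summing \eqref{quarter} over the classes modulo $2Q$, we arrive at \eqref{intro}.

\begin{theorem}\label{tmain}
Let $C$ be a coset of an integral lattice $Q$ of rank $n$. Then
\begin{equation}\label{main}
\bar\Th_C(q)\le\bigl(2\psi(q^2)\bigr)^n=\bar\Th_{(\Z+1/2)^n}(q),\qquad 0<q<1.
\end{equation}
Equality holds for some $q$ if and only if $Q$ has an orthonormal basis $e_1,\dots,e_n$
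and $C=Q+\frac12(e_1+\dots+e_n)$.
\end{theorem}
\begin{proof}
The coset $C$ is a disjoint union of $2^n$ sets $2Q+y$ with $y\in C$.
Since $Q+y=C$, Proposition \ref{pquarter} gives
\begin{equation}\label{piece}
\Th_{2Q+y}(q)=\Th_{Q+y/2}(q^4)\le q^{\mu(C)}\psi(q^2)^n .
\end{equation}
Adding these inequalities, we get \eqref{main}. By \eqref{rankone}, the coset
described in the theorem gives equality.

Conversely, suppose that equality holds for some $q$. Then \eqref{piece} is an equality
for every $y\in C$ at this $q$, and hence at all $q$. Take $y$ of minimal norm.
With $t=q^2$, the equality reads
\[
\sum_{v\in Q}t^{e(v)}=\psi(t)^n=1+nt+\cdots,\qquad e(v):=2|v|^2+2(v|y).
\]
Thus exactly $n$ vectors $v\in Q$ have $e(v)=1$. They are nonzero, and they have
norm $1$, because
\[
e(v)=|v|^2+\bigl(|y+v|^2-|y|^2\bigr)\ge|v|^2 .
\]
No two of them are opposite, since $e(v)+e(-v)=4|v|^2$. Their inner products
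are integers, so they are orthonormal. They span a self-dual sublattice of the
integral lattice $Q$, which must be $Q$ itself. Finally, $e(v)=1$ gives $(v|y)=-1/2$
for each of them, so $C$ has the required form.
\end{proof}

\begin{remark}
Let $Q$ be unimodular, and put $q=e^{-\pi\tau}$. By Poisson summation, both $\Th_C(q)$ and
$\Th_{(\Z+1/2)^n}(q)$ equal $\tau^{-n/2}(1+O(e^{-\pi/\tau}))$ as $\tau\to0$.
So in this limit \eqref{main} gives $\mu(C)\le n/4$; that is, the covering radius of
$Q$ is at most $\sqrt n/2$. In the limit $q\to0$, it gives the classical bound $2^n$ for
the number of shortest vectors in a coset.
\end{remark}

The theorem extends to the lattices that lie between an integral lattice and its dual.

\begin{corollary}\label{cdual}
Let $Q\subset P\subset Q^*$ be a lattice, and let $\kappa=[P:Q]$. Then every coset $C$ of
$P$ satisfies $\bar\Th_C(q)\le\kappa^{1/2}\bigl(2\psi(q^2)\bigr)^n$.
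\end{corollary}
\begin{proof}
We use the device known as Zarhin's trick. Since $\kappa-1$ is a sum of four squares,
quaternion multiplication provides an integer
$4\times4$ matrix $H$ with $H^{\mathsf T}H=(\kappa-1)I$. Consider the lattice
\[
\Gamma=\{(v,Hv+a)\mid v\in P^4,\ a\in Q^4\},
\]
which has index $\kappa^4$ in $P^8$. As $P\subset Q^*$, the inner product of two of its elements
is congruent to $\kappa(v|v')$ modulo $\Z$. This is an integer, because $\kappa P\subset Q$.
So $\Gamma$ is integral. The set $C^8$ is a union of $\kappa^4$ cosets of $\Gamma$, each of minimal
norm at least $8\mu(C)$. By Theorem \ref{tmain},
$\bar\Th_C(q)^8\le\kappa^4\bigl(2\psi(q^2)\bigr)^{8n}$.
\end{proof}

\subsection{Characters of Twisted Modules}
Let $\si$ be an isometry of $Q$, lifted to the lattice vertex algebra $V_Q$ as in \cite{BK}.
Denote by $\h_0$ the subspace of $\R\otimes Q$ fixed by $\si$, by $n_0$ its dimension, and by
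$\pi_0$ the orthogonal projection onto it. Write the other eigenvalues of $\si$ as
$e^{2\pi i a_j}$, where $0<a_j<1$ and $1\le j\le n-n_0$. The multiset of the $a_j$ is invariant
under $a\mapsto1-a$. Put $Q_0=Q\cap\h_0$ and $Q_1=Q\cap\h_0^\perp$.

We need the following facts from the classification of Bakalov and Kac
\cite[Sections 4.4--4.6]{BK}. Over the twisted Heisenberg algebra, an irreducible
$\si$-twisted $V_Q$-module $M$ is a direct sum of Fock modules, whose weights run over a
coset $C$ of $\pi_0Q$. All weights have the same multiplicity $d(\si)$, and $d(\si)^2$ is
the index in $Q_1$ of a sublattice that contains $(1-\si)Q$.
Thus, if $h$ is the lowest eigenvalue of $L_0$ on $M$, then
\begin{equation}\label{char}
\tr_Mq^{L_0-h}=d(\si)\,\bar\Th_C(q^{1/2})\prod_{m\ge1}(1-q^m)^{-n_0}
\prod_j\prod_{m\ge0}(1-q^{m+a_j})^{-1}.
\end{equation}

\begin{lemma}\label{lg}
For $0<a<1$, let
\[
g(a)=2\sin(\pi a)\prod_{m\ge0}(1-q^{m+a})^{-1}(1-q^{m+1-a})^{-1}.
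\]
Then $g(a)^{1/2}\le2\prod_{m\ge1}(1+q^m)^2$.
\end{lemma}
\begin{proof}
With $q=e^{-2\tau}$, we have
\[
(\log g)''(a)=\sum_{m\in\Z}\Bigl(\frac{\tau^2}{\sinh^2(\tau(m+a))}-\frac1{(m+a)^2}\Bigr)\le0 .
\]
Since $g(a)=g(1-a)$, it follows that $g(a)\le g(1/2)$. By Euler's identity,
\[
g(1/2)=2\prod_{m\ge1}(1+q^m)^2(1+q^{m-1/2})^2 .
\]
It remains to use $(1+q^{m-1/2})^2\le(1+q^{m-1})(1+q^m)$.
\end{proof}

\begin{theorem}\label{ttw}
Every irreducible $\si$-twisted $V_Q$-module $M$ satisfies
\begin{equation}\label{tw}
\tr_Mq^{L_0-h}\le2^n\prod_{m\ge1}(1+q^m)^{2n},\qquad 0<q<1.
\end{equation}
\end{theorem}
\begin{proof}
Let $\kappa=[Q:Q_0\oplus Q_1]$. The maps $\pi_0$ and $1-\si$ have kernels $Q_1$ and $Q_0$ on $Q$,
so
\[
[\pi_0Q:Q_0]=\kappa=[(1-\si)Q:(1-\si)Q_1].
\]
Therefore
\[
\kappa\,d(\si)^2\le[Q_1:(1-\si)Q_1]=\prod_j2\sin(\pi a_j).
\]
Since $Q_0\subset\pi_0Q\subset Q_0^*$, Corollary \ref{cdual} gives
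$\bar\Th_C(q^{1/2})\le\kappa^{1/2}(2\psi(q))^{n_0}$. Substituting these bounds in \eqref{char},
and using \eqref{psi} and the symmetry of the $a_j$, we find
\[
\tr_Mq^{L_0-h}\le\Bigl(2\prod_{m\ge1}(1+q^m)^2\Bigr)^{n_0}\prod_jg(a_j)^{1/2}.
\]
Now apply Lemma \ref{lg}.
\end{proof}

\begin{remark}
The proof works for any coset $C$ in \eqref{char}. For $Q=\Z^n$, $\si=1$ and
$C=(\Z+\frac12)^n$, formula \eqref{char} is the character of the Ramond sector of $n$ pairs
of charged free fermions, and \eqref{tw} is an equality.
\end{remark}

\end{document}
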